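\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\jet}{\mathbf j}
\newcommand{\ff}{\mathfrak f}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{Thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Entropy spectrum of self-shrinking surfaces]{Finiteness of the entropy spectrum and stability of the ends for self-shrinking surfaces}
\author{Claude}
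\date{Autonomous unpublished manuscript}

\begin{abstract}
We study properly embedded self-shrinkers of $\R^3$ with bounded genus and entropy. We prove that their entropy takes finitely many values, and that the number and the type of the ends are preserved under limits. In particular, closed embedded self-shrinkers of given genus have bounded diameter and form a compact space. No hypothesis is made on cylindrical ends.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In this paper we prove that embedded self-shrinking surfaces of bounded genus have only finitely many entropies below any given level. We view an end of the surface as an orbit of an infinite dimensional holomorphic system, and we turn the divergence of a formal series into a rigidity statement. Recall that a self-shrinker is a critical point $\Sigma\subset\R^3$ of the Gaussian area
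\[
F(\Sigma)=\frac1{4\pi}\int_\Sigma e^{-|X|^2/4}.
\]
Equivalently, $\sqrt{-t}\,\Sigma$ moves by mean curvature. The number $F(\Sigma)$ is then the entropy of $\Sigma$ \cite{CM1}. We denote by $\cS(g,\Lambda)$ the set of connected, properly embedded self-shrinkers without boundary, of genus at most $g$ and entropy at most $\Lambda$.

Colding and Minicozzi \cite{CM2} proved that $\cS(g,\Lambda)$ is compact for smooth convergence on compact sets. Whether $F$ takes finitely many values on it is a question arising from their work on generic flows \cite[Section 8]{CM1}. One has to show that $F$ is locally constant. Near a closed shrinker this follows from Simon's theorem \cite{Si}; see also \cite{CMa}. Near an asymptotically conical one it follows from the inequality of Chodosh and Schulze \cite{CS}, and near the round cylinder from the rigidity theorem of Colding, Ilmanen and Minicozzi \cite{CIM}. By L.~Wang \cite{Wa}, every remaining shrinker has an end asymptotic to a cylinder. Ilmanen \cite{Il} conjectured that no such shrinker exists, and to our knowledge this is open. The same ends are the obstacle to a diameter bound for closed shrinkers, which is a hypothesis in the compactness theorem of Ding and Xin \cite{DX}. Sun and Z.~Wang \cite{SW} showed that genus cannot escape to infinity, but this does not exclude long thin fingers.

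\medskip
\textit{The rotationally symmetric case.} Put $S=|X|^2/4$. A symmetric end close to the cylinder has squared radius approximately $2+4aS$, with $a$ small. For $a>0$ it opens into a thin cone \cite{KM}. For $a<0$ it can close up near $S_*=-1/(2a)$, with a cap modelled on the bowl soliton \cite{ADS}. The Gaussian area of the end has a formal expansion in powers of $a$.

When $a<0$ we may also go around $S_*$ in the complex plane, on either side. This gives two determinations of the area, whose difference is of size roughly $e^{-S_*}$. The difference does not vanish, because the expansion of the bowl at infinity diverges. Suppose now that there were a curve of complete shrinkers with $a\not\equiv0$, even a formal one. The total area would be constant along it, and the Phragm\'en--Lindel\"of principle would force the two determinations to agree to a much better precision. So there is no such curve. This is the mechanism behind our main result, Theorem \ref{main}, which says the following.

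\medskip
\noindent\textit{If $\Sigma_i\to\Sigma$ in $\cS(g,\Lambda)$, then for $i$ large $\Sigma_i$ has the same entropy as $\Sigma$, and the same numbers of conical and of cylindrical ends.}

\medskip
\textit{The general case.} Without symmetry there are infinitely many modes, and several ends may compete. We proceed in three steps.
\begin{itemize}[$\bullet$,leftmargin=*]
\item We solve the equation of an end along complex contours, in weighted spaces of Fourier coefficients (Section \ref{sec:ends} and the Appendix).
\item We reduce the problem to a formal power series $\hat E$ in finitely many variables. It is convergent on the set which corresponds to exactly cylindrical ends.
\item We compute the jump between two realizations of $\hat E$ and show that the contributions of different ends cannot cancel. It follows that all real critical arcs of $\hat E$ lie in that set.
\end{itemize}

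Computing an exponentially small term from an inner equation is the method of Kruskal and Segur \cite{KS}. The use of a Stokes phenomenon to exclude analytic relations is due, for ordinary differential equations, to Rolin, Sanz and Sch\"afke \cite{RSS}. We also use the Cauchy integral argument of Ramis and Sibuya \cite{RS}, and a desingularization device as in Wilkie \cite{Wi}.

\section{Ends, contours and the bowl equation}\label{sec:ends}

\subsection{Geometric setting}
We use the following known facts.
\begin{enumerate}[(G1)]
\item Every sequence in $\cS(g,\Lambda)$ has a subsequence which converges to an element of $\cS(g,\Lambda)$, smoothly on compact sets and with multiplicity one \cite{CM2}.
\item Every $\Sigma\in\cS(g,\Lambda)$ has finitely many ends, each \emph{conical} or \emph{cylindrical} \cite{Wa,SW}. For a conical end, the associated flow converges smoothly away from $0$ to a regular cone as $t\uparrow0$. For a cylindrical end, the translates along a ray from $0$ converge smoothly to the cylinder of radius $\sqrt2$ about that ray.
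\item On a shrinker, $|X|$ has no local minimum where $|X|>2$, because $\Delta|X|^2-\frac12X\cdot\nabla|X|^2=4-|X|^2$.
\end{enumerate}

Set $\kappa=10^{-7}$ and $\eta=\kappa^2/100$. We then take a small constant $\delta$, and finally a number $S_0$ which is large in terms of $\delta$ and of a fixed $\Sigma\in\cS(g,\Lambda)$. The constants in $O(\delta)$ do not depend on $\delta$ or $S_0$.

\subsection{The equation of an end}
Consider a surface swept out by curves $2\sqrt S\,\Gamma_S$, where $\Gamma_S$ lies in the unit sphere and has length element $d\sigma$ and normal velocity $V$. Its \emph{action} $4\pi F$ equals
\begin{equation}\label{action}
\iint 2e^{-S}\sqrt{1+4S^2V^2}\,d\sigma\,dS .
\end{equation}
Around the axis of a cylindrical end we use the stereographic coordinate $e^{-y+i\theta}$. The metric of the sphere is $\Omega^2(dy^2+d\theta^2)$, with $\Omega(y)=e^{-y}/(1+e^{-2y}/4)$. For graphs $y(\theta,S)$ the Lagrangian is
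\[
L=2e^{-S}\Omega W,\qquad W^2=1+y_\theta^2+4S^2\Omega^2y_S^2 .
\]
Given a small $a\in\C$, put
\begin{equation}\label{wq}
w=\frac1{2S}+a,\qquad q=4S^2w=2S+4aS^2,\qquad \eps=\frac1q,\qquad y=-\tfrac12\log w+v .
\end{equation}
Then $w'/w=-2\eps$ and $q'/q=2/S-2\eps$. With $P=qy_S=1+qv_S$ and $\Theta=\Omega^2/w$ we have $W^2=1+v_\theta^2+\eps\Theta P^2$, and the Euler--Lagrange equation reads
\[
\partial_S\frac{\Theta P}{W}-\frac{\Theta P}{W}+\partial_\theta\frac{v_\theta}{W}-\frac{\Omega'}{\Omega}\,\frac{1+\eps\Theta P^2}{W}=0 .
\]
Writing $\jet v=(v,v_\theta,v_{\theta\theta},qv_S,v_{S\theta},qv_{SS})$, this is
\begin{equation}\label{eq}
q(v_{SS}-v_S)+v_{\theta\theta}+2v=f(\jet v,\eps,w,1/S).
\end{equation}
Here $f$ is holomorphic near the origin, where both $f$ and $\partial f/\partial(\jet v)$ vanish.

The axis must be allowed to move. Let $\chi$ be smooth, equal to $0$ near $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $Y_\xi$, $\xi\in\R^2$, be the infinitesimal rotation about an axis orthogonal to the pole which moves the pole with velocity $\xi$. We apply the rotation $\exp\big(S_0^{-1/2}\chi(S/S_0)Y_\xi\big)$ to $\Gamma_S$. In the Lagrangian this replaces $P$ by
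\begin{equation}\label{frame}
P+qS_0^{-3/2}\chi'(S/S_0)\,(Y_\xi^y-Y_\xi^\theta v_\theta).
\end{equation}
So $f$ acquires an extra term supported in $[S_0,2S_0]$. This term is holomorphic in $(\jet v,\xi)$ and vanishes at $\xi=0$. It is bounded, with its $\theta$-derivatives, uniformly in $S_0$. From now on it is part of \eqref{eq}, and $\xi\in\C^2$.

\begin{remark}\label{maxp}
Let $q\geq1/\delta$ and $\xi=O(\delta)$. The difference $h$ of two real solutions with $\jet v=O(\delta)$ solves a linear elliptic equation
\[
q(h_{SS}-h_S)+h_{\theta\theta}+2h=O(\delta)\cdot\jet h .
\]
The function $e^{S/2}$ is a positive strict supersolution, so the comparison principle holds.

It follows that distinct ends of $\Sigma$ have disjoint limits in the unit sphere. Indeed, two cylindrical ends about the same ray would give a bounded $h>0$ with $a=0$. As $S^{1/2}$ is then a subsolution, there would be $c>0$ with $h\geq cS^{1/2}-c'e^{S/2}$ for all $c'>0$, which is absurd. Two conical ends are kept apart by the strong maximum principle for the flow. A conical end whose cone contained the ray of a cylindrical end would cross that end.
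\end{remark}

\subsection{Contours and functional setting}

\begin{defn}[Admissible contours]
Let $|a|S_0\le1/10$. A polygonal path $\gamma$ from $S_0$ to $T\in\C$, beginning with $[S_0,4S_0]$, is \emph{admissible} if along it
\[
|q|\ge1/\delta,\qquad|\arg dS|\le\tfrac\pi2-\tfrac\eta2,\qquad|\arg(\eps\,dS)|\le\tfrac\pi2-\tfrac\eta2 .
\]
When $a=0$ we also allow $\gamma=[S_0,\infty)$.
\end{defn}

Thus $\Re S$ increases and $|w|$ decreases along $\gamma$. We need two families of contours, for $|T|$ large.

\smallskip
\noindent\textbf{Type I.} The vertices are $S_0$, $|T|/100$, $T$. Since $q=2S(1+2aS)$, the contour is admissible in each of the following cases:
\begin{itemize}
\item $T$ is real and $2T|a|\le1-\eta$;
\item $|\arg T|\le2\kappa$ and $2|aT|\le1-\kappa/2$;
\item $|\arg T|\le2\kappa$, $|\arg a|\le1/10$ and $|aT|\le1$.
\end{itemize}

\noindent\textbf{Type II.} Let $T$ and $S_*=-1/(2a)$ lie within $10^{-4}R$ of a large real number $R$. Assume that $|q(T)|\ge2/\delta$ and $|\arg q(T)|\le3\pi/4$. The vertices are
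\[
S_0,\quad R/100,\quad T-e^{i\psi}R/100,\quad T,\qquad\text{with}\quad|\psi|\le\tfrac\pi3,\quad|\arg q(T)-\psi|\le\tfrac\pi2-\eta .
\]
The allowed $\psi$ form a nonempty interval. On the first two sides $|\arg(\eps\,dS)|\le\pi/3+1/10$. On the last one $q(T-re^{i\psi})=q(T)+2re^{i\psi}(1+\zeta)$ with $|\zeta|\le1/10$. So the contour is admissible. If $T$ is real and $\psi=0$, it is the real segment.

\smallskip
We write $v_k$ for the Fourier coefficients in $\theta$, $H^m$ for the Sobolev spaces of the circle, and $|D|$ for the multiplier $|k|$. Along $\gamma$ we use the weights
\[
\varpi=\Big|\frac{w}{w(S_0)}\Big|,\qquad\omega=\varpi+\frac{1+\log|w/w(T)|}{\delta|T|^2|w|},
\]
with $\omega=\varpi$ if $T=\infty$. The next two propositions are proved in the Appendix.

\begin{prop}[Cylindrical ends]\label{cyl}
Let $\gamma$ be admissible and $|\beta-1|\le10/|q(T)|$. Let $x=(b,\xi)$, where $b\in H^4$ has only modes $|k|\geq2$ and $\|b\|+|\xi|<\delta$. There is a solution $v$ of \eqref{eq} on $\gamma$ with
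\[
v_k(S_0)=b_k\ \ (|k|\ge2),\qquad v_k(T)=0\ \ (|k|\le1),\qquad1+q(T)v_0'(T)=\beta,
\]
the conditions at $T$ being dropped if $T=\infty$, and with the following properties.
\begin{enumerate}[(i)]
\item $\jet v=O(\delta\omega)$, and the part of $\jet v$ with zero mean in $\theta$ is $O(\delta\varpi)$.
\item The Cauchy data $\cC=(y,y_S)|_{S_0}\in H^4\times H^3$, the value $\jet v(T)$ and the action are holomorphic in $(x,a,T,\beta)$. They are real when the data and the contour are real. They do not change when the inner vertices of $\gamma$ move through admissible contours.
\item There are holomorphic maps $\cC_0,\cC_1$, with $\cC_0$ corresponding to $a=0$ and $T=\infty$, such that for all the contours of types I and II above
\[
\cC=\cC_0(x)+a\,\cC_1(x)+O(|T|^{-2}\log|T|).
\]
\item The given end of $\Sigma$ is the solution with $a=0$, $T=\infty$ and some $x^0=(b^0,0)$. The solutions on real contours converge to it on compact sets as $x\to x^0$ and $T\to\infty$ with $4T|a|\le1$.
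\item The Dirichlet component of $\cC_0(x)+a\,\cC_1(x)$ is a local biholomorphism at $(x^0,0)$. The derivative in $b$ of the Neumann component is $-q(S_0)^{-1/2}|D|(1+O(\delta))$, modulo compact operators.
\end{enumerate}
\end{prop}

For a conical end we let $(\theta,y)$ be Fermi coordinates around the link, of length $2\pi l$, with $\theta$ proportional to arclength. We set $q=4l^2S^2$ and write $y=y_\Sigma+v$, where $y_\Sigma$ describes $\Sigma$.

\begin{prop}[Conical ends]\label{con}
For all Dirichlet data at $S_0$ close in $H^4$ to those of $\Sigma$ there is a solution on $[S_0,\infty)$. Its Cauchy data and its action depend holomorphically on the Dirichlet data. The derivative of the Neumann data at $\Sigma$ is as in Proposition \ref{cyl}(v). Every solution for which $\jet v$ and its $\theta$-derivatives of order at most $4$ are uniformly small enough belongs to this family.
\end{prop}

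\subsection{The bowl equation}
Near $S_*$ the symmetric solutions are governed by
\begin{equation}\label{bowl}
\frac{d\beta}{dq}=\ff(q,\beta):=\frac{1-\beta+\beta^2(2-\beta)/q}{2\beta}.
\end{equation}
This is the equation of a translating graph $u(r)$, in the variables $q=r^2$ and $\beta=r/u_r$; compare \cite{CSS}. It has a saddle-node at $(q,\beta)=(\infty,1)$. By the classical theory \cite{HKM}, it has a unique solution with $\beta=1+1/q+O(q^{-2})$ for $|q|$ large and $|\arg q-\pi|<5\pi/4$, and this solution is real on the negative axis. We call $\beta^+$ its restriction to $-\pi/4<\arg q\le\pi$, and we put $\beta^-(q)=\overline{\beta^+(\bar q)}$.

\begin{lemma}\label{stokes}
As $q\to+\infty$ one has $|\beta^+(q)-\beta^-(q)|=e^{-q/2}q^{O(1)}$.
\end{lemma}

\begin{proof}
The difference solves a linear equation with coefficient $-\frac12+O(1/q)$, so it suffices to show that it is not identically zero. If it were, $\beta^\pm$ would glue to a function holomorphic at $\infty$. Then $h=1-1/\beta=\sum_{n\ge1}h_nq^{-n}$ would converge. Equation \eqref{bowl} reads $h(1-h)^2=(1-2h)/q-2h'$, that is,
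\[
h=(1-h)^{-2}\Big(q^{-1}+\sum_{n\ge2}2(n-1)h_nq^{-n-1}\Big).
\]
By induction all the $h_n$ are positive and $h_{n+1}\ge2(n-1)h_n$. So the series diverges.
\end{proof}

\section{Main result and consequences}

\begin{Thm}\label{main}
Let $\Sigma_i\in\cS(g,\Lambda)$ converge to $\Sigma$ smoothly on compact sets. Then for all large $i$:
\begin{enumerate}[(a)]
\item $F(\Sigma_i)=F(\Sigma)$;
\item $\Sigma_i$ is diffeomorphic to $\Sigma$, and has as many conical ends and as many cylindrical ends as $\Sigma$.
\end{enumerate}
Moreover, the links of the conical ends converge smoothly and the axes of the cylindrical ends converge.
\end{Thm}

Together with (G1) this gives the following statements.

\begin{cor}
The entropy takes finitely many values on $\cS(g,\Lambda)$.
\end{cor}

\begin{cor}
The closed embedded self-shrinkers of genus $g$ in $\R^3$ form a compact space in the smooth topology. In particular their diameter and curvature are bounded in terms of $g$.
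\end{cor}

\begin{proof}
Their entropy is bounded in terms of $g$ by \cite{DX}. By Theorem \ref{main}(b), a limit of such surfaces has no ends.
\end{proof}

\begin{cor}
The asymptotically conical elements of $\cS(g,\Lambda)$ form a compact set, and their links form a smoothly compact family of embedded curves. In particular, the cone of an end cannot be arbitrarily thin.
\end{cor}

\begin{remark}
We do not prove Ilmanen's conjecture. The theorem does show that a counterexample cannot be a limit, in $\cS(g,\Lambda)$, of shrinkers with fewer cylindrical ends.
\end{remark}

\section{Proof of the main result}

If $\Sigma$ is closed, the connected surfaces $\Sigma_i$ are eventually small graphs over it, and the theorem follows from \cite[Theorem 3]{Si}. So let $\Sigma$ be noncompact. From now on constants may depend on $\Sigma$, $\delta$ and $S_0$.

\subsection{Finite dimensional reduction}\label{sec:red}
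Let $K=\Sigma\cap\{S\le S_0\}$. Dirichlet eigenvalues are strictly monotone with respect to the domain, so we may choose $S_0$ such that the Jacobi operator of $K$ has no Dirichlet kernel. We describe nearby surfaces as graphs along a smooth family of analytic transversal curves, which are the $y$-lines near $\partial K$. By the implicit function theorem in $H^{9/2}(K)$, nearby Dirichlet data in $H^4$ bound a unique nearby solution, and it depends holomorphically on them.

Let $x$ now collect the Dirichlet data of the conical ends and the parameters $(b,\xi)$ of the cylindrical ones. Let $a=(a_j)$, where $j$ labels the cylindrical ends, and $|a|=\max_j|a_j|$. For each $j$ choose \emph{terminal data} $\lambda_j$ of one of two kinds:
\begin{itemize}
\item $\lambda_j=(T_j,\beta_j)$, for a contour of type I;
\item $\lambda_j=(q_j,\beta_j)$, for a contour of type II. Here $T_j$ is the root of $q(T_j)=q_j$ near $-1/(2a_j)$.
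\end{itemize}
All the $|T_j|$ will be comparable to one large number $R$. For fixed $\lambda=(\lambda_j)$, the admissible $a$ will contain a polydisc of radius comparable to $1/R$ around each value that we use.

These data determine a solution on each end. Let $\Phi$ be their Dirichlet data at $S_0$, and fill in $K$ with the solution having the same data. Let $\cM\in H^3(\partial K)$ be the inner flux $L_{y_S}$ minus the outer one. For real data, the pieces fit smoothly if and only if $\cM=0$. With $\Pi$ the projection on the modes $|k|\le k_0$, define
\[
\cT_\lambda(x,a)=\big(\Pi\Phi,\,(1-\Pi)\cM\big).
\]
By Proposition \ref{cyl}(iii),
\begin{equation}\label{Tl}
\cT_\lambda=\cT+O(R^{-2}\log R),
\end{equation}
where $\cT$ is holomorphic, affine in $a$ and independent of $\lambda$.

Near $\partial K$ the principal part of the equation is within $O(\delta)$ of $q\partial_S^2+\partial_\theta^2$. So the Dirichlet-to-Neumann operator of $K$ is $q^{-1/2}|D|(1+O(\delta))$ on each circle, modulo compact operators. That of an end has the opposite sign. Hence, for $k_0$ large, the derivative of $(1-\Pi)\cM$ in the modes $|k|>k_0$ is invertible. This holds whether we freeze $\Pi\Phi$, or freeze $a$ and the remaining components of $x$, because the two derivatives differ by the truncation of a fixed finite rank operator.

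The first version, with Proposition \ref{cyl}(v), shows that $\cT$ is a local biholomorphism at the point representing $\Sigma$. Let $\cP$ be the finite dimensional manifold on which the second component of $\cT$ vanishes. The second version shows that the restrictions $\alpha_j$ of the $a_j$ to $\cP$ are part of a real coordinate system $p=(z,\alpha)\in\C^d$, centred at $\Sigma$.

By \eqref{Tl} and Cauchy's estimate, $\cT^{-1}\cT_\lambda-\mathrm{Id}$ has Lipschitz constant $O(R^{-1}\log R)$. So the equation $\cT_\lambda(x,a)=\cT(p)$ has a unique solution near $p$. It is holomorphic in $(p,\lambda)$ and satisfies
\begin{equation}\label{inv}
(x,a)=p+O(R^{-2}\log R),\qquad\text{in particular}\quad a=\alpha+O(R^{-2}\log R).
\end{equation}
Let $E(p,\lambda)$ be the total action of this configuration, minus $4\pi F(\Sigma)$, plus the following term for each cylindrical end:
\[
U=4\pi e^{-T}w(T)^{1/2}\big(1+\beta^2/q(T)\big)^{-1/2}.
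\]
Integration by parts along the contours gives the first variation formula
\begin{equation}\label{var}
\begin{gathered}
dE=\langle\Pi\cM,d\,\Pi\Phi\rangle+\sum_jB_j,\\
B=\int_0^{2\pi}\big[L_{y_S}(\dot y-y_S\,dT)+L\,dT\big]_{S=T}\,d\theta+dU .
\end{gathered}
\end{equation}
Here $\dot y$ is the variation of the last curve. It is the differential of $y(\theta,T)$ plus a term $Y^y-Y^\theta y_\theta$, where $Y$ is an infinitesimal rotation of size $O(|d\xi|)$.

Since $\Pi\Phi$ depends only on $p$, the first term of \eqref{var} vanishes when $p$ is fixed. Moreover, by Cauchy's estimates,
\begin{equation}\label{crude}
B_j=O(R^Ce^{-\Re T_j}).
\end{equation}

Let $E_R(p)$ correspond to $T_j=R$ and $\beta_j=1$ for all $j$. It is real holomorphic for $z$ in a fixed ball and $2R|\alpha|\le1-\frac32\eta$, and
\begin{equation}\label{dR}
\partial_RE_R=O(R^Ce^{-R}).
\end{equation}
Hence its Taylor coefficients in $\alpha$ converge as $R\to\infty$, and define a series
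\[
\hat E\in\R\{z\}[[\alpha]].
\]
Let $\hat E_N$ be its truncation to degrees less than $N$ in $\alpha$. Summing the Taylor remainders of the differences $E_{R+1}-E_R$, we get
\begin{equation}\label{exp}
E_R-\hat E_N=O_N(R^{-N})\qquad\text{for every }N.
\end{equation}
In such estimates each derivative costs a factor $R$, on a slightly smaller domain.

\subsection{Comparison with the nearby shrinkers}
The surfaces $\Sigma_i$ have Dirichlet data $\Phi_i$ at $S_0$, which converge smoothly to those of $\Sigma$. By Proposition \ref{cyl}(v), on each cylindrical end they are the Dirichlet component of $\cC_0(x)+a'\cC_1(x)$, for a unique nearby real pair $(x,a')$. Let $a'_i$ be the vector of these numbers $a'$, and set
\[
R_i=\frac1{20|a_i'|}\in(0,\infty].
\]
Note that $R_i\to\infty$.

\begin{lemma}\label{comp}
Let $i$ be large. If $a_i'=0$, then $\Sigma_i$ is the configuration with infinite contours given by a real point $p_i=(z_i,0)$ of $\cP$. If $a'_i\neq0$, there is a real point $p_i=(z_i,\alpha_i)$ with $\alpha_i\ne0$ and
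\begin{equation}\label{almost}
\nabla\hat E_N(p_i)=O_N(|\alpha_i|^{N-1})\qquad\text{for every }N .
\end{equation}
In both cases $p_i\to0$.
\end{lemma}

\begin{proof}
Surround the ends of $\Sigma$ by narrow open cones, disjoint away from $0$; this is possible by Remark \ref{maxp}. Compare the flows $\sqrt{-t}\,\Sigma_i$ with small spheres centred on the unit sphere. This shows that, for $S_0$ and $i$ large, $\Sigma_i\cap\{S\ge S_0\}$ lies in these cones.

On the link of a conical end, the flow of $\Sigma$ has Gaussian density one at time $0$. By White's theorem \cite{Wh}, the flows of $\Sigma_i$ converge smoothly there, up to $t=0$. So the corresponding graphs converge smoothly as functions of $(\theta,1/S)$, and they belong to the family of Proposition \ref{con}. By (G3), $\Sigma_i$ has nothing else in that cone.

Now consider a cylindrical end. As in \eqref{inv}, there is a real solution $v$ on $[S_0,R_i]$ with $\beta=1$, with the Dirichlet data of $\Sigma_i$, and with $a=a'+O(R_i^{-2}\log R_i)$. Let $R'\le R_i/2$ be maximal such that, inside the cone and for $S_0\le S<R'$, the surface $\Sigma_i$ is a single graph $v+h$ in the frame of $v$, with $|\jet h|\le\delta$. By Proposition \ref{cyl}(iv), $R'\to\infty$. Since $h(S_0)=0$, Remark \ref{maxp} gives
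\begin{equation}\label{hsmall}
|h|\le\delta e^{(S-R')/2}.
\end{equation}

We claim that $R'=R_i/2$ for large $i$. Suppose that this fails along a subsequence. Translate $\Sigma_i$ so that the point $S=R'/10$ of the axis goes to the origin. We may assume that $2aR'/10$ has a limit $t_*$, and then $|t_*|\le1/100$. By \eqref{hsmall} and Proposition \ref{cyl}(i), the translates converge to a whole cylinder of squared radius $2(1+t_*)$. By pseudolocality and uniqueness \cite{INS,CY}, the translated flows converge smoothly to the cylinders of squared radius $2(t_*-t)$, for $-1<t<t_*$.

Take $t$ near $-1/10$ and rescale. We find that near $S=R'$ the surface $\Sigma_i$ is smoothly $o(1)$-close to the cylinder of squared radius $2+4aR'$. So is the graph of $v$. Therefore $\jet h=o(1)$ there, the component $qh_S$ being controlled by the equation. The graph thus continues beyond $R'$, and by (G3) no new component appears. This contradicts maximality and proves the claim.

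If $R_i=\infty$, then $h=0$ by \eqref{hsmall}, which gives the first assertion. Otherwise, \eqref{hsmall} and elliptic estimates at $S_0$ show that the configuration with the Dirichlet data $\Phi_i$ has $\cM=O(e^{-cR_i})$. Let $p_i=\cT^{-1}(\Pi\Phi_i,0)$. The configuration attached to $p_i$ is within $O(e^{-cR_i})$ of the previous one. By \eqref{var} and \eqref{crude}, $\nabla E_{R_i}(p_i)=O(e^{-cR_i})$. Finally $\alpha_i=a'_i+O(R_i^{-2}\log R_i)$, so $|\alpha_i|$ is comparable to $1/R_i$, and \eqref{exp} gives \eqref{almost}.
\end{proof}

\subsection{Two realizations and their difference}
Fix real numbers $\ell_j\in[-1,1]$ with $\min_j\ell_j=-1$. Let $s$ be large with $|\arg s|\le\kappa$, and consider the points $p$ with
\[
|2s\alpha_j-\ell_j|\le\eta/4\qquad\text{for all }j.
\]
Let $J=\{j:\ell_j\le-1/(1+2\kappa)\}$. We define $E^\pm(p,s)=E(p,\lambda^\pm)$ by the terminal data
\begin{align*}
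T_j&=(1+\kappa)s,&\beta_j&=1&&(j\notin J,\ \text{type I}),\\
q_j&=10\kappa se^{\pm2\pi i/3},&\beta_j&=\beta^\pm(q_j)&&(j\in J,\ \text{type II}).
\end{align*}
These two functions are holomorphic in $(p,s)$. For contours of type II, \eqref{wq} and \eqref{inv} give
\begin{equation}\label{Tj}
T_j=-\frac1{2\alpha_j}-\frac{q_j}2+O\Big(\frac{|q_j|^2}{|s|}\Big)+O(\log|s|),
\end{equation}
where the first implied constant is at most $1$.

\begin{lemma}\label{side}
We have $E^\pm=E_R+O(e^{-|s|/2})$ with $R=(1-10\kappa)|s|$. If $\arg s=\pm\kappa$, then also
\[
E^\pm=E_R+O(|s|^Ce^{-R})\qquad\text{with }R=(1-2\eta)|s|.
\]
\end{lemma}

\begin{proof}
We join the terminal data by a path and integrate \eqref{crude}, with $p$ fixed. The $\beta_j$ can be moved freely in their discs. For $j\notin J$ we move $T_j$ along a segment, through contours of type I.

For the first statement and $j\in J$, we turn $q_j$ to the positive axis and then move $T_j$ to $R$.

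For the second statement let $\arg s=\kappa$; the other sign is symmetric. The point $-1/(2a_j)$ lies above the real axis, at height about $\kappa|s|$. Start from the real segment ending at $R$, and raise $\psi$ from $0$ to $\pi/3$. Move $T_j$ to the right along the real axis until $\arg q_j=2\pi/3+\kappa$; at that moment $|q_j|<3\kappa|s|$. Then increase $|q_j|$ to $10\kappa|s|$. Throughout, $\Re T_j\ge R-O(\log|s|)$.
\end{proof}

Let $q_*=\log|s|$. Let $\lambda^*$ be obtained from $\lambda^\pm$ by setting $(q_j,\beta_j)=(q_*,\Re\beta^+(q_*))$ for $j\in J$. Write $T_j^*$ for the corresponding end points. By \eqref{Tj},
\begin{equation}\label{rj}
T_j^*=-\frac1{2\alpha_j}+r_j(p),\qquad r_j=O(\log|s|).
\end{equation}
The functions $r_j$ are holomorphic in $p$, and they are real when $s$ and $p$ are real.

\begin{prop}[The jump]\label{jump}
There is a number $c(s)$, with $|c(s)|=|s|^{-3/2+o(1)}$, such that
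\[
E^+-E^-=c(s)\Big(\sum_{j\in J}\frac{s}{T_j^*}\,e^{-T^*_j}+o\big(\max_{j\in J}|e^{-T_j^*}|\big)\Big).
\]
\end{prop}

\begin{proof}
We keep $p$ fixed. At first we let $q_*/2\le|q_j|\le2\log^2|s|$ for all $j\in J$. Denote by $\rho$ any quantity of the form $|s|^{-1}\log^C|s|$.

\emph{Step 1: the forms $B_j$.} By \eqref{inv}, \eqref{Tj} and Cauchy's estimates in $(q_j,\beta_j)_{j\in J}$, we have $dT_j=O(\log^C|s|)$ and $d\xi_j=O(\rho/|s|)$. Drop the index $j\in J$. At $S=T$ we have $w=q/(4T^2)$, and by Proposition \ref{cyl}(i) the nonconstant part of $\jet v$ is $O(|w|)$. A rotation of size $|d\xi|$ contributes $O(|w|^{-1/2}|d\xi|)$ to $\dot y$. So, up to errors $O(\rho)$,
\[
\dot y=-\frac{dq}{2q},\qquad P=\beta,\qquad\Theta=1,\qquad W=\Big(1+\frac{\beta^2}q\Big)^{1/2}.
\]
Substitute these in \eqref{var} and factor out $4\pi e^{-T}w^{1/2}$. The coefficient of $dT$ is $W-\beta^2/(qW)-1/W=0$. What remains is
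\[
\frac{(1-\beta)\,dq}{2qW}-\frac{dW}{W^2}=-\frac{\beta}{qW^3}\big(d\beta-\ff(q,\beta)\,dq\big).
\]
Therefore
\begin{equation}\label{dE}
dE=-\sum_{j\in J}M_j\big(d\beta_j-\ff(q_j,\beta_j)\,dq_j\big)+O(\mu\rho),
\end{equation}
where
\[
M_j=\frac{2\pi\beta_j}{q_j^{1/2}(1+\beta_j^2/q_j)^{3/2}}\,\frac{e^{-T_j}}{T_j},\qquad\mu=\max_{j\in J}|M_j|.
\]
By \eqref{crude}, the ends $j\notin J$ are absorbed in the error. Note that the derivatives of $\log M_j$ are $O(\log^C|s|)$.

\emph{Step 2: the main term.} Keep $q_j=q_*$ and move all the $\beta_j$ from $\beta^-(q_*)$ to $\beta^+(q_*)$. By Lemma \ref{stokes}, this segment has length $|s|^{-1/2+o(1)}$. So $M_j=M_j^*(1+o(1))$ on it, where a star denotes the value at $\lambda^*$. Hence $E$ changes by
\[
-\big(\beta^+(q_*)-\beta^-(q_*)\big)\Big(\sum_{j\in J}M^*_j+o(\mu^*)\Big).
\]
This is an expression of the announced form. It remains to show that the passage from the two ends of this segment to $\lambda^\pm$ changes $E$ by $O(\mu^*\rho)$. We treat the sign $+$.

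\emph{Step 3: along the solution of the bowl equation.} One end at a time, and keeping $\beta_j=\beta^+(q_j)$, turn $q_j$ to the argument $2\pi/3+\arg s$ and then increase its modulus to $\log^2|s|$. Along this path $\Re q_j$ decreases. The path is tangent to $Z_j=\partial_{q_j}+\ff\,\partial_{\beta_j}$.

Put $A_l=-\partial_{\beta_l}E$. By \eqref{dE}, $A_l=M_l+O(\mu\rho)$ and $Z_jE=O(\mu\rho)$. Differentiate the last estimate in $\beta_l$, on a disc of radius $\log^{-C}|s|$. Since $\partial_\beta\ff=-\frac12+O(1/q)$, we obtain
\[
Z_jA_j=\big(\tfrac12+O(1/q_j)\big)A_j+O(\mu\rho),\qquad Z_jA_l=O(\mu\rho)\quad(l\ne j).
\]
Here $\mu$ is comparable to $\max_l|A_l|$, and $\int|dq_j/q_j|=O(\log\log|s|)$. Gronwall's lemma gives $\mu\le\mu^*\log^C|s|$ along the path. So $E$ changes by $O(\mu^*\rho)$.

\emph{Step 4: the far part.} Finally, increase each $|q_j|$ to $10\kappa|s|$. During this motion \eqref{Tj} gives $\Re T_j\ge\Re T_j^*+\frac1{10}\log^2|s|$ for all $j\in J$. By \eqref{crude}, the change of $E$ is again $O(\mu^*\rho)$.
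\end{proof}

\subsection{Formal critical arcs}

\begin{prop}\label{arcs}
Let $\hat p=(\hat z,\hat\alpha)\in(t\,\R[[t]])^d$ satisfy $\nabla\hat E(\hat p(t))=0$. Then $\hat\alpha=0$.
\end{prop}

\begin{proof}
Suppose that $\hat\alpha$ has finite order $n$. Note that $\hat E(\hat p(t))=\hat E(0)=0$.

\emph{Step 1: an arc given by the implicit function theorem.} Consider the real algebra generated by $t$, $p$, $\hat E$ and all the derivatives of $\hat E$. Let $I$ be the ideal of the elements which vanish on the arc. Choose $G=(G_1,\dots,G_m)$ in $I$, with $m$ maximal, such that $\partial_pG$ has rank $m$ along the arc. We may assume that the minor in the first $m$ variables has finite order $e$.

Take $N>e+n$, and let $p_0(t)$ be the Taylor polynomial of $\hat p$ of degree $2N$. Substitute $p=p_0(t)+(t^Nu,t^{2N}u')$. Truncating the adjugate matrix of that minor, we find a polynomial matrix $A(t)$ such that
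\begin{equation}\label{ift}
t^{-N-e}A(t)\,G(t,p)=u+O(t).
\end{equation}
So $G=0$ defines $u$ as a formal series in $(t,u')$.

By the maximality of $m$, the derivations tangent to $\{G=0\}$ given by Cramer's rule preserve $I$. Hence the restriction of an element of $I$ to $\{G=0\}$ has all its $u'$-derivatives equal to zero along the arc, and so vanishes identically. We may therefore replace $\hat p$ by the solution with $u'=0$. This does not change the leading terms of $\hat\alpha$.

Write $\hat\alpha_j=c_jt^n+\dots$, and number the ends so that $|c_1|$ is maximal. Put
\[
s=-\frac1{2c_1t^n},\qquad\ell_j=-\frac{c_j}{c_1}.
\]
Fix a ray of the $t$-plane on which $s>0$, and the sector $|\arg s|\le\kappa$ around it.

\emph{Step 2: realizations.} In \eqref{ift} we can replace $\hat E$ by $E^\pm(\cdot,s)$ on this sector. We can also replace it by $E_R$ on the annulus $|(1-2\eta)|s|-R|\le2$. By \eqref{exp} and Lemma \ref{side}, the left hand side keeps the same asymptotic expansion in $t$. So it has a unique small zero, holomorphic in $t$. We obtain maps $p^\pm(t)$ and $p_R(t)$, asymptotic to $\hat p$. Put
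\[
\varphi^\pm=(E^\pm,\nabla E^\pm)(p^\pm),\qquad\varphi_R=(E_R,\nabla E_R)(p_R).
\]
These functions are $O(|t|^k)$ for every $k$, uniformly in $R$. If two realizations of $\hat E$ differ by at most $\Delta$ within distance $2|t|^N$ of $p_0(t)$, then the corresponding $p$ and $\varphi$ differ by $O(|s|^C\Delta)$.

\emph{Step 3: the functions $\varphi_R$.} For integers $R\ge R_0$, let $C_R$ be the circle $(1-2\eta)|s|=R$ in the $t$-plane. Consider the function which equals $\varphi_R$ between $C_{R-1}$ and $C_R$. It is flat at $t=0$, and by \eqref{dR} its jump across $C_R$ is $O(R^Ce^{-R})$. Apply Cauchy's formula to its quotient by $t^{nR}$. On $C_{R-1/2}$ we get
\[
|\varphi_R|\le R^C\sum_{R'\ge R_0}R'^{\,C}e^{-R'}\Big(\frac{R'}R\Big)^R\le R^{C'}e^{-R}.
\]
By \eqref{dR} and the maximum principle, a bound of the same form holds between these circles. Lemma \ref{side} now gives
\begin{equation}\label{good}
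\varphi^\pm=O(e^{-(1-3\eta)|s|})\qquad\text{for }\arg s=\pm\kappa .
\end{equation}

\emph{Step 4: the upper bound.} Near the arc, Proposition \ref{jump} and \eqref{rj} give
\begin{equation}\label{up}
|E^+-E^-|\le e^{-(1-o(1))\Re s}.
\end{equation}
The same bound follows for $\varphi^+-\varphi^-$ and $p^+-p^-$. With \eqref{good}, this shows that $\varphi^\pm=O(e^{-(1-3\eta)|s|\cos\kappa})$ for $\arg s=\mp\kappa$. By the Phragm\'en--Lindel\"of principle, $\varphi^\pm=O(e^{-\sigma s})$ for $s>0$, where
\[
\sigma=(1-3\eta)\,\frac{1+\cos\kappa}{2\cos\kappa}\in\Big(1,\frac32\Big).
\]
Expand $E^+$ to second order at $p^+$. Using the bounds on $\varphi^\pm$ and $p^+-p^-$, we find
\begin{equation}\label{toosmall}
(E^+-E^-)(p^-(t))=O(e^{-\sigma s})\qquad\text{for }s>0 .
\end{equation}

\emph{Step 5: the lower bound.} On our ray $t^n$ is real. So at $p^-(t)$ we have $\Im z=O(|t|)$ and $\Im\alpha=O(|t|/s)$. The $r_j$ in \eqref{rj} are real at real points, so Cauchy's estimates give $\Im r_j=O(|t|\log s)=o(1)$.

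Furthermore, $-1/(2\alpha_j)$ is a polynomial in $1/t$ with real coefficients, plus $o(1)$. Hence on the ray
\[
\Im T_j^*=\pi_j(1/|t|)+o(1),\qquad j\in J,
\]
where the $\pi_j$ are real polynomials \emph{without constant term}. By Weyl's theorem on polynomial sequences, there are points $t\to0$ of the ray at which all the $\pi_j(1/|t|)$ tend to $0$ modulo $2\pi$. At these points every term of the sum in Proposition \ref{jump} has argument $o(1)$, so there is no cancellation. Since $T_1^*=s(1+o(1))$, we get
\[
|(E^+-E^-)(p^-(t))|\ge e^{-(1+o(1))s}.
\]
This contradicts \eqref{toosmall}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the real Nullstellensatz for formal series \cite[Chapter IV]{Ru}, a series which vanishes on all the real formal arcs of an ideal lies in the real radical of that ideal. So Proposition \ref{arcs} yields an identity
\[
\Big(\sum_j\alpha_j^2\Big)^{2m}+\sum_lg_l^2=\sum_lh_l\,\partial_{p_l}\hat E\qquad\text{in }\R[[z,\alpha]].
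\]
The local ring $\R\{z\}[[\alpha]]$ is henselian, and it is excellent by \cite[Theorem 102]{Ma}. By Popescu's theorem \cite{Po}, polynomial equations over such a ring which are solvable in its completion are solvable in the ring. So we may take $g_l,h_l\in\R\{z\}[[\alpha]]$. Truncating in $\alpha$, we get for every $N$ and all small real $p$
\[
|\alpha|^{4m}\le C_N\big(|\nabla\hat E_N(p)|+|\alpha|^{N-1}\big).
\]
For $N>4m+1$ this is incompatible with \eqref{almost}. Hence $a'_i=0$ for all large $i$.

By Lemma \ref{comp}, $\Sigma_i$ is then the configuration with infinite contours attached to $(z_i,0)$. By Proposition \ref{cyl}(i), the ends corresponding to cylindrical ends of $\Sigma$ are cylindrical, and their axes converge. The other ends are conical with smoothly converging links, as shown in the proof of that lemma. This proves (b) and the last assertion.

The action of the configuration with infinite contours attached to $(z,0)$ is a real analytic function of $z$. Its differential is $\langle\Pi\cM,d\,\Pi\Phi\rangle$, so $0$ and the $z_i$ are critical points. An analytic function is locally constant on its critical set, and (a) follows.
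\end{proof}

\appendix
\section{Linear estimates and construction of the ends}

In this appendix $C$ and $c$ do not depend on $\delta$, $S_0$ or the contour.

\subsection{One Fourier mode}\label{mode}
Along an admissible contour $|\eps\,dS|$ is comparable to $-d\log|w|$. We have $\eps=(w-a)^2/w$ and $a=w(T)-1/(2T)$, and also $1/|S|=2|\eps w|^{1/2}$. It follows that
\begin{equation}\label{weights}
|\eps|+|w|+|S|^{-1}\le C\delta\omega,\qquad\varpi\le\omega\le C,\qquad\int_\gamma\omega\,|\eps\,dS|\le C .
\end{equation}

Consider the equation $q(v''-v')-\nu v=f$ with $\nu=k^2-2$. Put
\[
\mu_\pm=\tfrac12\big(1\pm\sqrt{1+4\nu\eps}\big),\qquad u=v'-\mu_-v .
\]
Then $\mu_+\mu_-=-\nu\eps$, and the equation becomes
\begin{equation}\label{system}
v'=\mu_-v+u,\qquad u'=\mu_+u+\eps\tilde f,\qquad\tilde f=f-q\mu_-'v .
\end{equation}
On the contour $|\arg\eps|\le\pi-\eta$. So $|\mu_+|$ is comparable to $1+|k||\eps|^{1/2}$, and $q\mu_-'=O(\delta\omega|\nu|)$. For $|k|\ge2$ the arguments of $\mu_+$ and $-\mu_-$ lie between $0$ and $\arg\eps$. Admissibility therefore gives
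\[
\Re(\mu_+dS)\ge c|\mu_+dS|\quad(\text{all }k),\qquad\Re(\mu_-dS)\le-c|\mu_-dS|\quad(|k|\ge2).
\]
For bounded $k$ we have $\mu_-=-\nu\eps+O(\eps^2)$. This has two consequences. For $|k|\ge3$, the second inequality remains true with $\mu_-+2\eps$ on the left. For $|k|\le2$, by \eqref{weights},
\begin{equation}\label{kernel}
\Big|\exp\int_{S'}^S\mu_-\Big|\le C\,\Big|\frac{w(S)}{w(S')}\Big|^{\nu/2}.
\end{equation}

We integrate $u$ backwards from $T$. We integrate $v$ forwards from $S_0$ if $|k|\ge2$, and backwards from $T$ if $|k|\le1$. Let
\[
[v]_k=(1+k^2)|v_k|+|q\mu_+u_k|+|qv_k''| ,
\]
which dominates the $k$-th coefficient of $\jet v$. For a triple of weights $m=(m_0,m_1,m_2)$ put
\[
\|f\|_m^2=\sum_k(1+k^2)^2\sup_\gamma\Big|\frac{f_k}{m_{\min(|k|,2)}}\Big|^2 .
\]

\begin{lemma}\label{lin}
With zero boundary data, $\|[v]\|_m\le C\|f\|_{m'}$ in each of the following cases:
\begin{enumerate}[(1)]
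\item $m=(\omega,\varpi^2,\varpi)$ and $m'=\big(\omega^2+\delta^{-1}(|\eps|+|w|),\ \varpi^2,\ \omega\varpi\big)$;
\item $m=(\varpi^{-1},1,\varpi^{-1})$ and $m'=(\omega\varpi^{-1},1,\varpi^{-1})$;
\item $m=m'=(1,1,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The weights and $q\mu_+$ have logarithmic derivative $O(\delta)$. So $|\tilde f|\le m'$ implies $|q\mu_+u|\le Cm'$, that is, $|u|\le Cm'|\mu_-/\nu|$. For $|k|\ge3$ this gives $|\nu v|\le Cm$, by the inequality for $\mu_-+2\eps$.

For $|k|\le2$ we use \eqref{kernel} and integrate in $\log|w|$. In the borderline cases, which are $|k|=2$ in (1) and $k=0$ in (2), we use the integrability of $\omega$ from \eqref{weights}. For $k=0$ in (1), the term $\omega^2$ is handled in the same way, because $|w|\omega$ decreases. The other term is at most $C\delta^{-1}(|w|+|T|^{-2}|w|^{-1})$, and it produces the logarithm in $\omega$. The remaining integrals are geometric.

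The bound on $qv''$ follows from the equation. Finally $\omega m\le Cm'$, so the term $q\mu_-'v$ is absorbed for small $\delta$.
\end{proof}

\subsection{Proof of Proposition \ref{cyl}}
We add the boundary conditions $u_k(T)=0$ for $k\ne0$. For $k=0$ the stated conditions give $q(T)u_0(T)=\beta-1$. The boundary data contribute $O(\delta)$ to $\|[v]\|_m$, with $m$ as in case (1).

Checking the classes $|k|=0$, $|k|=1$ and $|k|\geq2$ of two factors, one finds
\begin{equation}\label{prod}
\|f_1f_2\|_{m'}\le C\|f_1\|_{(\omega,\varpi^2,\varpi)}\|f_2\|_m
\end{equation}
in cases (1) and (2). The point is that a product can contribute to the modes $\pm1$ only if one factor has $|k|=1$ or both have $|k|\ge2$. In case (3) the norm is an algebra norm. By \eqref{weights}, the functions $\eps$, $w$ and $1/S$ have norm $O(\delta)$. On $[S_0,2S_0]$, where $\xi$ acts, all the weights are comparable to $1$.

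Thus the right hand side of \eqref{eq} is $O(\delta)$ at $v=0$, and it has Lipschitz constant $O(\delta)$ on a ball of radius $C\delta$. The contraction principle gives the solution, and (i).

\emph{Proof of (ii).} Parametrize the sides of $\gamma$ affinely. The iterates are then holomorphic in all the parameters and vertices, and real for real data. If we project the equation on finitely many modes, it becomes a holomorphic ordinary differential equation beyond $2S_0$. Its solution continues analytically to nearby contours, so by uniqueness it is independent of the inner vertices. The projected solutions converge to $v$, because the contractions are uniform.

\emph{Proof of (iii).} Take two solutions with the same $(x,a)$, whose contours both begin with $[S_0,R]$, where $8R|a|\le1$. On $[S_0,R]$ their difference has zero data at $S_0$ for $|k|\ge2$. Its data at $R$ are bounded by the weights of case (1). Apply case (2) and \eqref{prod}, with $\omega$ the sum of the weights of the two contours. The difference has norm at most
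\begin{equation}\label{diff}
C\delta\,\omega(R)\,\varpi(R).
\end{equation}

Let $R_l=2^lS_0$ for $l\geq2$. Let $D_l$ be the difference of the values of $\jet v(S_0)$ for the real contours ending at $R_{l+1}$ and $R_l$, with $\beta=1$. By \eqref{diff}, $D_l=O(\delta4^{-l})$ on the disc $|a|\le1/(8R_l)$. So the constant terms of the $D_l$ in $a$ are $O(\delta4^{-l})$, and their linear coefficients are $O(\delta S_02^{-l})$. On half that disc, each second order remainder is $O(\delta S_0^2|a|^2)$. Summing over $l$ gives (iii) for the real dyadic contours.

A contour of type I or II begins with a dyadic segment of length comparable to $|T|$, and it has $|w(T)|\ge|T|^{-2}$. Then \eqref{diff} is $O(|T|^{-2}\log|T|)$, and (iii) follows.

\emph{Proof of (iv).} By (G2), the end of $\Sigma$ is a graph with $a=0$ and $\xi=0$, for which $\jet v$ tends to $0$ with all its $\theta$-derivatives. For the component $qv_S$ this follows from the equation. Being bounded, this solution satisfies the integral equations with $T=\infty$. For $S_0$ large it coincides with ours, by uniqueness in the norm of case (3). The convergence on compact sets follows from \eqref{diff}.

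\emph{Proof of (v).} The modes $|k|\ge2$ of $y(S_0)$ equal $b$. By \eqref{wq} and the bound on the linear coefficients of the $D_l$, the derivative of $y(S_0)$ with respect to $S_0a$ is $-1+O(\delta)$.

In the linearization with respect to $\xi$, the leading forcing term is the one added to $P$ in \eqref{frame}. To leading order $Y_\xi^y=-w^{-1/2}\,\xi\cdot(\cos\theta,\sin\theta)$. Integrating \eqref{system} for $k=\pm1$, we find that the derivative of $y(S_0)$ is $\xi\mapsto-\sqrt2\,\xi\cdot(\cos\theta,\sin\theta)$, up to $O(\delta)$. So the Dirichlet map has invertible differential.

Finally $v_k'=\mu_-v_k+u_k$, where $\mu_-=-q^{-1/2}|k|+O(1)$ as $k\to\infty$. The derivative of $(q\mu_+u_k)_k$ in $b$ is $O(\delta)$. This gives the statement on the Neumann data. \qed

\subsection{Proof of Proposition \ref{con}}
In Fermi coordinates the Lagrangian \eqref{action} is
\[
2e^{-S}\big(l^2(\cos y-k_g\sin y)^2(1+4S^2y_S^2)+y_\theta^2\big)^{1/2},
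\]
where $k_g(\theta)$ is the geodesic curvature of the link. By (G2), $y_\Sigma$ is a smooth function of $(\theta,1/S)$ which vanishes at $S=\infty$. So the equation for $v$ is
\[
q(v_{SS}-v_S)+v_{\theta\theta}=f(\theta,S,\jet v).
\]
Here $f$ is holomorphic in $\jet v$, uniformly smooth in $\theta$, and zero at $\jet v=0$. In its linear part the coefficients of $v$ and $v_\theta$ are bounded, and the others are $O(1/S_0)$.

We use \eqref{system} with $\nu=k^2$, and integrate all the $v_k$ forwards. Case (3) of Lemma \ref{lin} holds with the same proof. Since $\int\eps\,dS=O(1/S_0)$, we have in addition, for zero data,
\[
|v_k|\lesssim\min(k^{-2},S_0^{-1})\sup|f_k|,\qquad\text{hence}\qquad(1+|k|)|v_k|\lesssim S_0^{-1/2}\sup|f_k| .
\]
So for $S_0$ large the whole linear part of $f$ is a small perturbation. The holomorphic implicit function theorem gives the family and its local uniqueness. The action converges thanks to the factor $e^{-S}$. The statement on the Neumann data follows as in the proof of (v), the terms in $v$ and $v_\theta$ contributing a compact operator. \qed

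\end{document}
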